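\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\hh}{\underline{\mathbf{h}}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
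\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Hypersurfaces of large dimension or large degree]
{Integer points on hypersurfaces\\ of large dimension or large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For each $k\geq 2$, a polynomial of degree $d$ in $n$ variables with
non-singular leading form is shown to have $O(B^{n-k+\ve})$ integer zeros of
height at most $B$, uniformly in its coefficients, for all but finitely many
of the pairs $(d,n)$ that satisfy the necessary conditions $d\geq k$ and
$n\geq 2k-1$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\in \ZZ[x_1,\dots,x_n]$ be a polynomial of degree $d\geq 2$, whose
leading form $F$ is non-singular, and let
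$$
N(f;B)=\#\{\x\in \ZZ^n: |\x|\leq B,~f(\x)=0\},
$$
for $B\geq 1$. This quantity can be large for two reasons. By the pigeonhole
principle, the form $x_1^d+\dots+x_n^d$ takes some value at $\gg B^{n-d}$
points of the box $|\x|\leq B$. On the other hand, the form
$x_1^d-x_2^d+x_3^d-\dots\pm x_n^d$ vanishes on a rational subspace of
dimension $\lfloor n/2\rfloor$. Given an integer $k\geq 2$, it follows that the
estimate
\begin{equation}\label{eq:goal}
N(f;B)=O_{d,n,\ve}(B^{n-k+\ve})
\end{equation}
can only hold for all such $f$ and all $\ve>0$ if
\begin{equation}\label{eq:nec}
d\geq k \quad \text{ and } \quad n\geq 2k-1.
\end{equation}
It seems reasonable to expect that these conditions are also sufficient.

When $k=2$ and $f$ is a form, \eqref{eq:goal} is the dimension growth
conjecture for non-singular hypersurfaces, whose proof was completed by
Browning and Heath-Brown \cite{BHB}. Much less is known for larger $k$. Using a
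$q$-analogue of van der Corput's method, Heath-Brown \cite{HB94} has shown that
$$
N(f;B)=O_f(B^{n-3+15/(n+5)}),
$$
for $d\geq 3$ and $n\geq 5$. Marmon \cite{marmon} introduced a second
differencing step and reached an exponent of the shape $n-4+O(1/n)$ for
$d\geq 4$. This tends to $n-4$ without attaining it. More recently, Verzobio
\cite{verzobio} has established \eqref{eq:goal} with $k=3$ for forms of degree
$d\geq 50$ in $n\geq 5$ variables. Finally, the circle method of Birch
\cite{birch} gives $N(F;B)=O_F(B^{n-d})$ when $n>(d-1)2^d$. Here the number of
variables must grow with the degree and the implied constant depends on the
form.

Our purpose is to treat every value of $k$, as follows.

\begin{theorem}\label{t:main}
Let $k\geq 2$ and assume that \eqref{eq:nec} holds. Suppose that
$$
n\geq k^22^k \quad \text{ or } \quad d\geq (2k)^{4k}.
$$
Then \eqref{eq:goal} holds for every $f\in \ZZ[x_1,\dots,x_n]$ of degree $d$
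with non-singular leading form. In particular, for each $k$, the conditions
\eqref{eq:nec} are sufficient for \eqref{eq:goal} with at most finitely many
exceptions $(d,n)$.
\end{theorem}

For example, the exponent $n-4+\ve$ is admissible in every degree $d\geq 4$ as
soon as $n\geq 256$. We are not aware of an earlier result of this kind for any
$k\geq 4$. We are unable to treat the finitely many remaining pairs. The factor
$2^k$ arises from repeated use of Cauchy's inequality, and we do not know how
to replace it by a polynomial in $k$.

Theorem \ref{t:main} is the union of three estimates, the first two of which
permit singularities. For a form $F$ of degree $d\geq 2$ over a field, put
$$
\rank(F)=n-\dim\{\x\in \AA^n: \nabla F(\x)=\0\}.
$$
Over $\QQ$, the form is non-singular precisely when $\rank(F)=n$.

\begin{theorem}\label{t:n}
Let $d>k\geq 2$. Let $f\in \ZZ[x_1,\dots,x_n]$ have degree $d$ and leading form
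$F$, with $\rank(F)\geq k^22^k$. Then $N(f;B)=O_{d,n}(B^{n-k})$.
\end{theorem}

The point of this result is that the condition on the rank does not involve
$d$. The next result covers the boundary case $k=d$. It shows that, in
essentially the same number of variables, the upper bound in Birch's theorem
holds independently of the coefficients at the cost of a factor $B^\ve$.

\begin{theorem}\label{t:birch}
Let $f\in \ZZ[x_1,\dots,x_n]$ have degree $d\geq 2$ and leading form $F$, with
$\rank(F)\geq d2^d$. Then $N(f;B)=O_{d,n,\ve}(B^{n-d+\ve})$ for any $\ve>0$.
\end{theorem}

The last result allows the least possible number of variables.

\begin{theorem}\label{t:d}
Let $k\geq 2$, $n\geq 2k-1$ and $d\geq (2k)^{4k}$. Let
$f\in \ZZ[x_1,\dots,x_n]$ have degree $d$ and non-singular leading form. Then
$N(f;B)=O_{d,n}(B^{n-k})$.
\end{theorem}

Taking $k=\lceil n/2\rceil$, we obtain the optimal bound
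$N(f;B)=O_{d,n}(B^{\lfloor n/2\rfloor})$ whenever $n\geq 3$ and
$d\geq (n+1)^{2n+2}$. Theorem \ref{t:main} follows from Theorem \ref{t:d} if
$d\geq (2k)^{4k}$. If $n\geq k^22^k$ it follows from Theorem \ref{t:n} or
Theorem \ref{t:birch}, according as $d>k$ or $d=k$.

\medskip

Let us describe the main steps in the proofs. As in \cite{HB94} and
\cite{marmon}, we weaken the equation $f(\x)=0$ to a congruence modulo an
integer $Q$ of our choosing, and we difference the resulting exponential sums
along multiples of divisors of $Q$. In those papers $Q$ is a product of two or
three distinct primes, and the argument ends with an appeal to Deligne's
estimates. This requires control over the singularities of differenced
polynomials, which becomes harder with each step.

In \S \ref{s:full} we take $Q$ to be a prime power of order $B^k$. The benefits
of such moduli for short exponential sums go back to Postnikov
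\cite{postnikov}. For us, they turn the iterated differences of $f$ into
iterated derivatives. The geometry then reduces to a variant of Birch's device
\cite{birch} of intersecting with a diagonal, which works equally well after
any number of steps.

This argument gives nothing when $Q$ has order $B^d$, since some of the
exponential sums with large denominator can then be large. In \S \ref{s:free}
we take $Q$ to be a product of many small primes, and we count the large sums
without trying to locate them. We use the repulsion principle of Rydin Myerson
\cite{RM}, which has its origins in work of Bentkus and G\"otze \cite{BG}. In
our setting it asserts that if two sums are large, then the difference of their
frequencies has either a very small or a very large denominator.

Theorem \ref{t:d} is proved in \S \ref{s:degree} by iterating the determinant
method, in the manner of Salberger and Wooley \cite{SW} and of Ellenberg,
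Lawrence and Venkatesh \cite{ELV}. The Lefschetz hyperplane theorem ensures
that each variety we meet has large degree until the middle dimension is
reached. The iteration loses a small power of $B$, which we recover by showing
that few linear spaces of small height lie on the hypersurface.

\section{Auxiliary facts about polynomials}

\subsection{Notation}

We write $|\x|=\max_i|x_i|$ and $e(z)=e^{2\pi iz}$, and we let $\|z\|$ be the
distance from $z$ to the nearest integer. For a vector $\y$ we put
$$
\Delta_{\y}\phi(\x)=\phi(\x+\y)-\phi(\x), \quad
\partial_{\y}=\sum_{i=1}^n y_i\frac{\partial}{\partial x_i}.
$$
All implied constants may depend on $d$ and $n$, but never on the coefficients
of $f$. Since $N(f;B)\leq (2B+1)^n$, we may always assume that $B$ is large in
terms of the parameters on which the constants are allowed to depend.

We will make frequent use of the following standard estimate.

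\begin{lemma}\label{l:trivial}
Let $K$ be an algebraically closed field and let $V\subset \AA_K^N$ be a closed
set of dimension at most $m$, cut out by polynomials of degree at most $D$.
Then $\#(V\cap S^N)=O_{D,N}((\#S)^m)$ for any non-empty finite set
$S\subset K$.
\end{lemma}

\begin{proof}
By B\'ezout's theorem the degrees of the components of $V$ have sum at most
$D^N$. An irreducible variety of degree $e$ and dimension $j$ has at most
$e(\#S)^j$ points in $S^N$. This follows by induction on $j$, on choosing a
coordinate $x_i$ which is not constant on the variety and intersecting with the
hyperplanes $x_i=s$ for $s\in S$.
\end{proof}

\subsection{Good primes}

Until the end of \S \ref{s:free}, we suppose that $f\in \ZZ[x_1,\dots,x_n]$ has
degree $d\geq 2$ and leading form $F$, and we fix an integer $r$ such that
$1\leq r\leq \rank(F)$.

\begin{definition}
A prime $p$ is {\em good} for $f$ if $p>d$ and the reduction of $F$ modulo $p$
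has rank at least $r$.
\end{definition}

The uniformity in our estimates comes from the next result, which is modelled
on an argument of Heath-Brown \cite[Thm.~4]{HB02}.

\begin{lemma}\label{l:good}
Let $B\geq 2$. There exist $g\in \ZZ[x_1,\dots,x_n]$ of degree $d$, whose
leading form has rank at least $r$, and a positive integer $D\leq B^{O(1)}$,
such that $N(f;B)\leq N(g;B)$ and every prime $p\nmid D$ is good for $g$.
\end{lemma}

\begin{proof}
Let $\mathcal{A}$ be the affine space over $\ZZ$ which parameterises forms $G$
of degree $d$. The equations $\nabla G(\x)=\0$ define a closed subscheme of
$\mathcal{A}\times \PP^{n-1}$, which is proper over $\mathcal{A}$. The locus in
$\mathcal{A}$ where the fibre has dimension at least $n-r$ is therefore closed.
Thus there is a finite set of integer polynomials $\Phi$ in the coefficients of
$G$, depending only on $d,n$ and $r$, such that over any field we have
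$\rank(G)<r$ if and only if they all vanish at $G$. We regard each $\Phi$ as a
function on polynomials of degree at most $d$, through their part of degree
$d$, and we fix one for which $\Phi(f)\neq 0$.

Let $U$ be the space of rational polynomials of degree at most $d$ which vanish
at all the points counted by $N(f;B)$. It is defined by linear equations whose
coefficients are integers of modulus at most $B^d$. By Cramer's rule it has a
basis of integer polynomials with coefficients of modulus at most $B^{O(1)}$.
Since $f\in U$, the restriction of $\Phi$ to $U$ is not identically zero. Hence
$\Phi(g)\neq 0$ for some linear combination $g$ of the basis with coefficients
in $\{0,\dots,\deg\Phi\}$. The part of $g$ of degree $d$ has rank at least
$r\geq 1$, and so is non-zero. We may take $D=d!\,|\Phi(g)|$.
\end{proof}

We henceforth replace $f$ by $g$. For any positive integer $M$ and large $B$,
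the integer $D$ has $O_M(1)$ prime factors exceeding $\frac12B^{1/M}$. Thus the
interval $(\frac12B^{1/M},B^{1/M}]$ contains any prescribed number of good
primes, once $B$ is large enough in terms of $d,n,M$ and that number.

\subsection{Iterated derivatives}

Let $1\leq \ell\leq d$ and write $\hh=(\h_1,\dots,\h_{\ell-1})$. We define the
vector of integer polynomials
$$
\Psi_\ell(\x;\hh)=\partial_{\h_1}\cdots\partial_{\h_{\ell-1}}\nabla f(\x).
$$
In particular
$\partial_{\h_1}\cdots\partial_{\h_{\ell}}f(\x)=\Psi_\ell(\x;\hh).\h_\ell$.

\begin{lemma}\label{l:polar}
Let $p$ be a good prime and let $\bc\in \FF_p^n$. Then
$$
\#\{(\x,\hh)\in \FF_p^{\ell n}: \Psi_\ell(\x;\hh)=\bc\}\ll p^{\ell n-r}.
$$
\end{lemma}

\begin{proof}
We work over $\overline{\FF}_p$. Let $V\subset \AA^{\ell n}$ be defined by
$\Psi_\ell(\x;\hh)=\bc$. These equations have total degree at most $d-1$ in
$(\x,\hh)$, and their homogeneous parts of degree $d-1$ define the cone
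$$
V_0:\quad \partial_{\h_1}\cdots\partial_{\h_{\ell-1}}\nabla F(\x)=\0.
$$
The points at infinity on the projective closure of $V$ lie in the
projectivisation of $V_0$, whence $\dim V\leq \dim V_0$.

Let $L$ be the diagonal $\x=\h_1=\dots=\h_{\ell-1}$, which has codimension
$(\ell-1)n$. By Euler's identity, the equations for $V_0$ restrict on $L$ to
$$
\frac{(d-1)!}{(d-\ell)!}\,\nabla F(\x)=\0.
$$
Since $p$ is good, it follows that $\dim (V_0\cap L)\leq n-r$. Every component
of $V_0$ meets $L$ at the origin, and so
$\dim V_0\leq n-r+(\ell-1)n=\ell n-r$. An application of Lemma \ref{l:trivial}
completes the proof.
\end{proof}

\section{Exponential sums: the basic estimate}\label{s:basic}

By a {\em weight} we will mean a smooth function $w:\RR^n\to \RR$, supported in
$[-2,2]^n$, whose partial derivatives of order at most $2n$ are $O(1)$. Fix a
non-negative weight $w_0$ which is equal to $1$ on $[-1,1]^n$ and put
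$$
S(\alpha)=\sum_{\x\in \ZZ^n}w_0(\x/B)e(\alpha f(\x)).
$$
For any positive integer $Q$ we have
\begin{equation}\label{eq:start}
N(f;B)\leq \sum_{\substack{\x\in \ZZ^n\\ Q\mid f(\x)}}w_0(\x/B)
=\frac1Q\sum_{a \bmod Q}S(a/Q).
\end{equation}
Both of our choices of $Q$ will be handled using the following result.

\begin{lemma}\label{l:basic}
Let $1\leq \ell\leq d$, let $m$ be a product of $t$ distinct good primes and
let $b$ be an integer coprime to $m$. Let $q_1,\dots,q_\ell$ be positive
integers such that $q_im\leq B$ for each $i$. Suppose that $\phi:\ZZ^n\to \RR$
satisfies
\begin{equation}\label{eq:hyp}
\Delta_{q_1\h_1}\cdots\Delta_{q_\ell\h_\ell}\phi(\x)\equiv
\frac{b\,\Psi_\ell(\x;\hh).\h_\ell}{m} \bmod{1},
\end{equation}
for all $\x,\h_1,\dots,\h_\ell\in \ZZ^n$. Then, for any weight $w$, we have
$$
\sum_{\x\in \ZZ^n}w(\x/B)e(\phi(\x))\ll_t B^nm^{-r/2^{\ell-1}}.
$$
\end{lemma}

\begin{proof}
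Let $T$ denote the sum in question. Suppose that $v:\ZZ^n\to \CC$ is supported
in $|\x|\leq 2B$ and that $qm\leq B$. Then
$$
m^n\sum_{\x}v(\x)=\sum_{|\x|\leq 3B}~\sum_{\h\in \{0,\dots,m-1\}^n}v(\x+q\h),
$$
and so Cauchy's inequality yields
$$
\left|\frac1{B^{n}}\sum_{\x}v(\x)\right|^2\ll
\frac{1}{m^{n}}\sum_{|\h|<m}
\left|\frac1{B^{n}}\sum_{\x}v(\x+q\h)\overline{v(\x)}\right|.
$$
We apply this with $q=q_1,\dots,q_{\ell-1}$ in turn, using Cauchy's inequality
to pass each square inside the sums over the earlier shifts. This gives
\begin{equation}\label{eq:vdc}
\left|\frac{T}{B^n}\right|^{2^{\ell-1}}\ll
\frac{1}{m^{(\ell-1)n}}\sum_{|\h_1|,\dots,|\h_{\ell-1}|<m}
\frac{|T(\hh)|}{B^n},
\end{equation}
where
$$
T(\hh)=\sum_{\x}w_{\hh}(\x/B)e(\psi(\x)), \quad
\psi=\Delta_{q_1\h_1}\cdots\Delta_{q_{\ell-1}\h_{\ell-1}}\phi.
$$
Here $w_{\hh}$ is the product of $w$ and $2^{\ell-1}-1$ of its translates, and
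so is again a weight. (When $\ell=1$ there is no differencing and
\eqref{eq:vdc} is trivial.)

Fix $\hh$ and put $q=q_\ell$ and $Y=B/q$, so that $Y\geq m$. According to
\eqref{eq:hyp} we have
\begin{equation}\label{eq:linear}
\psi(\bu+q\y)\equiv \psi(\bu)+\frac{b\,\Psi_\ell(\bu;\hh).\y}{m}\bmod{1},
\end{equation}
for all $\bu,\y\in \ZZ^n$. Let $G(\y)=w_{\hh}((\bu+q\y)/B)$ and let
$\be_1,\dots,\be_n$ be the standard basis. For any $\bth\in \RR^n$ and
$I\subset\{1,\dots,n\}$, we have
\begin{align*}
\prod_{i\in I}(e(-\theta_i)-1)^2\sum_{\y}G(\y)e(\bth.\y)
&=\sum_{\y}\Big(\prod_{i\in I}\Delta_{\be_i}^2\Big)G(\y)\,e(\bth.\y)\\
&\ll Y^{n-2\#I}.
\end{align*}
On taking $I=\{i:Y\|\theta_i\|\geq 1\}$, we deduce that
$$
\sum_{\y}G(\y)e(\bth.\y)\ll Y^n\prod_{i=1}^n(1+m\|\theta_i\|)^{-2}.
$$
Put $W(\bc)=\prod_{i}(1+m\|c_i/m\|)^{-2}$. Breaking $T(\hh)$ into residue
classes modulo $q$ and using \eqref{eq:linear}, we find that
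$$
\frac{|T(\hh)|}{B^n}\ll \frac1{q^n}\sum_{\bu \bmod q}W(b\Psi_\ell(\bu;\hh)).
$$

The vector $b\Psi_\ell(\bu;\hh)\bmod m$ is periodic in $\bu$ modulo $q$, by
\eqref{eq:linear}. It is also periodic modulo $m$. Hence the average over
$\bu\bmod q$ is equal to the average over $\bu \bmod m$, and \eqref{eq:vdc}
becomes
$$
\left|\frac{T}{B^n}\right|^{2^{\ell-1}}\ll
\frac{1}{m^{\ell n}}\sum_{\bc \bmod m}W(\bc)\,
\#\{(\bu,\hh)\bmod m: b\Psi_\ell(\bu;\hh)\equiv \bc \bmod m\}.
$$
The cardinality on the right is $O_t(m^{\ell n-r})$, by Lemma \ref{l:polar} and
the Chinese remainder theorem. Since $\sum_{\bc\bmod m}W(\bc)\ll 1$, the lemma
follows.
\end{proof}

\section{Square-full moduli}\label{s:full}

In this section we establish the following more flexible version of
Theorem~\ref{t:n}.

\begin{theorem}\label{t:flex}
Let $2\leq L\leq d$ and $M\geq 2$ be integers, and put $J=L(M-1)+1$. Then
$$
N(f;B)\ll_M B^{n-J/M}+B^{n-r/(2^{L-1}M)}.
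$$
\end{theorem}

To deduce Theorem \ref{t:n} we take $L=k+1$, $M=k$ and $r=k^22^k$. Then $J=k^2$
and both terms are equal to $B^{n-k}$.

Choose a good prime $p\in (\frac12B^{1/M},B^{1/M}]$. We will apply
\eqref{eq:start} with $Q=p^J$.

\begin{lemma}\label{l:power}
Let $2\leq j\leq J$ and suppose that $p\nmid b$. Then
$$
S(b/p^j)\ll B^np^{-r/2^{L-1}}.
$$
\end{lemma}

\begin{proof}
Put $\ell=\min\{L,j-1\}$. Then $\ell\leq j-1\leq \ell(M-1)$, and so we may
write
$$
j-1=i_1+\dots+i_\ell, \quad 1\leq i_1,\dots,i_\ell\leq M-1.
$$
Now $\Delta_{\y_1}\cdots\Delta_{\y_\ell}f(\x)$ is an integer polynomial in
$\x,\y_1,\dots,\y_\ell$. It vanishes whenever some $\y_\nu=\0$, so that each of
its monomials has positive degree in every $\y_\nu$. The monomials which are
linear in every $\y_\nu$ add up to
$\partial_{\y_1}\cdots\partial_{\y_\ell}f(\x)$. On substituting
$\y_\nu=p^{i_\nu}\h_\nu$, each of the other monomials becomes divisible by
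$p^j$. Therefore
$$
\Delta_{p^{i_1}\h_1}\cdots\Delta_{p^{i_\ell}\h_\ell}f(\x)\equiv
p^{j-1}\Psi_\ell(\x;\hh).\h_\ell \bmod{p^j}.
$$
This shows that \eqref{eq:hyp} holds for $\phi=bf/p^j$, with $m=p$ and
$q_\nu=p^{i_\nu}$. Moreover $q_\nu m\leq p^M\leq B$. Since $\ell\leq L$, the
result follows from Lemma \ref{l:basic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flex}]
By Lemma \ref{l:power}, the fractions $a/Q$ with reduced denominator at least
$p^2$ contribute $O(B^np^{-r/2^{L-1}})$ to \eqref{eq:start}. The remaining
fractions contribute
$$
\frac1Q\sum_{a\bmod p}S(a/p)
=\frac{p}{Q}\sum_{\substack{\x\in \ZZ^n\\ p\mid f(\x)}}w_0(\x/B).
$$
Since $p$ is good, $f$ is not identically zero modulo $p$ and so has
$O(p^{n-1})$ zeros in $\FF_p^n$. As $p\leq B$, this contribution is
$O(B^np^{-J})$. We conclude by recalling that $p>\frac12B^{1/M}$.
\end{proof}

\section{Square-free moduli}\label{s:free}

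We now prove Theorem \ref{t:birch}, and so we take $r=d2^d$. Let $M$ be a
positive integer, on which the implied constants in this section may depend,
and put $P=B^{1/M}$. Let $Q$ be a product of $dM$ distinct good primes from the
interval $(\frac12P,P]$. Then $B^d\ll Q\leq B^d$.

Let $\Gamma=Q^{-1}\ZZ/\ZZ$. For $\beta\in \Gamma$ we write $\omega(\beta)$ for
the number of primes dividing the reduced denominator of $\beta$. The
repulsion principle takes the following shape.

\begin{lemma}\label{l:repel}
There is a constant $C=C(d,n,M)>0$ with the following property. Let
$t\in\{1,\dots,M\}$ and let $\alpha,\alpha'\in \Gamma$ be such that
$$
t\leq \omega(\alpha-\alpha')\leq dM-(d-1)t.
$$
Then $\min\{|S(\alpha)|,|S(\alpha')|\}\leq CB^nP^{-dt}$.
\end{lemma}

\begin{proof}
Choose rational representatives for $\alpha,\alpha'$ and write
$\alpha-\alpha'=b/q$ in lowest terms. Our hypothesis allows us to factorise
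$q=mq_1\cdots q_d$, where $m$ has exactly $t$ prime factors and each $q_i$ has
at most $M-t$. In particular $q_im\leq P^M=B$ and $m\gg P^t$.

As in \cite{RM}, we write
$$
S(\alpha)\overline{S(\alpha')}=\sum_{|\z|\leq 4B}~\sum_{\x\in \ZZ^n}
w_0\left(\frac{\x}{B}\right)w_0\left(\frac{\x+\z}{B}\right)e(\phi_{\z}(\x)),
$$
where $\phi_{\z}(\x)=\alpha f(\x)-\alpha'f(\x+\z)$. This is a polynomial of
degree $d$ in $\x$, with leading form $bF/q$. Its terms of lower degree are
annihilated by $d$ difference operators, whence
$$
\Delta_{q_1\h_1}\cdots\Delta_{q_d\h_d}\phi_{\z}(\x)
=\frac{bq_1\cdots q_d}{q}\,\partial_{\h_1}\cdots\partial_{\h_d}F
=\frac{b\,\Psi_d(\x;\hh).\h_d}{m}.
$$
The function $\y\mapsto w_0(\y)w_0(\y+\z/B)$ is a weight, uniformly in $\z$.
Applying Lemma \ref{l:basic} with $\ell=d$ to each inner sum, we obtain
$$
|S(\alpha)S(\alpha')|\ll B^{2n}m^{-r/2^{d-1}}\ll B^{2n}P^{-2dt},
$$
as required.
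\end{proof}

For $t\in\{1,\dots,M\}$ we put
$$
E_t=\{\alpha\in \Gamma: |S(\alpha)|>CB^nP^{-dt}\}.
$$

\begin{lemma}\label{l:large}
We have $\#E_t\ll P^{dt}$.
\end{lemma}

\begin{proof}
Let $Q'$ be a divisor of $Q$ with exactly $dM-(d-1)t$ prime factors and let
$\Gamma'\subset \Gamma$ be the subgroup of order $Q'$. Its index is at most
$P^{(d-1)t}$. If $\alpha,\alpha'\in E_t$ lie in the same coset of $\Gamma'$,
then $\omega(\alpha-\alpha')\leq dM-(d-1)t$, and so Lemma \ref{l:repel} forces
$\omega(\alpha-\alpha')<t$. Since $Q$ has $O(1)$ divisors, there are $O(P^t)$
elements $\beta\in \Gamma$ with $\omega(\beta)<t$. Thus each coset contains
$O(P^t)$ elements of $E_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:birch}]
We have $E_1\subset \dots\subset E_M\subset \Gamma$. On $E_1$ we use the
trivial bound $S(\alpha)\ll B^n$. For $1\leq t<M$ we have
$S(\alpha)\ll B^nP^{-dt}$ on $E_{t+1}\setminus E_t$, and outside $E_M$ we have
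$S(\alpha)\ll B^nP^{-dM}$. Lemma \ref{l:large} now gives
$$
\sum_{\alpha\in \Gamma}|S(\alpha)|\ll
B^n\left(P^d+\sum_{t=1}^{M-1}P^{d(t+1)}P^{-dt}+QP^{-dM}\right)\ll B^nP^d.
$$
Hence $N(f;B)\ll B^{n-d+d/M}$, by \eqref{eq:start}. It remains to take
$M=\lceil d/\ve\rceil$.
\end{proof}

\section{Hypersurfaces of large degree}\label{s:degree}

We turn to the proof of Theorem \ref{t:d}. Throughout this section $f$ has
non-singular leading form $F$ and degree $d\geq (2k)^{4k}$. Varieties are taken
over $\Qbar\subset \CC$.

\subsection{Reduction to the case $n=2k-1$}

Suppose that $n>\nu=2k-1$. Let $\y$ be a vector of $\nu$ variables and let $A$
be an $(n-\nu)\times\nu$ matrix. The discriminant of the form $F(\y,A\y)$ is a
polynomial of degree $O(1)$ in the entries of $A$. It is not identically zero,
by Bertini's theorem, and so it is non-zero at some integer matrix $A$ with
entries $O(1)$. Every point counted by $N(f;B)$ can be written as
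$(\y,A\y+\z)$, with $|\y|\leq B$ and $|\z|\ll B$. For each of the
$O(B^{n-\nu})$ choices of $\z$, the polynomial $f(\y,A\y+\z)$ has degree $d$
and non-singular leading form. Since $n-\nu+k-1=n-k$, it suffices to prove
Theorem \ref{t:d} when $n=\nu$.

From now on we put
$$
a=k-1, \quad n=2a+1, \quad \delta=\frac{a}{2k}=\frac12-\frac1{2k}.
$$
Our task is to show that $N(f;B)\ll B^a$.

\subsection{Covering by subvarieties}

We require two results from the determinant method. The first is due to
Heath-Brown \cite[Thm.~14]{HB02} for hypersurfaces and to Broberg
\cite[Thm.~1]{broberg} in general (see also Salberger \cite{salberger}).

\begin{lemma}\label{l:det}
Let $Y\subset \PP^N$ be a geometrically integral variety defined over $\QQ$, of
dimension $m\geq 1$ and degree $e$. Let $\ve>0$. Then the rational points of
$Y$ with height at most $B$ lie on $O_{e,N,\ve}(B^{(m+1)/e^{1/m}+\ve})$
hypersurfaces of degree $O_{e,N,\ve}(1)$, none of which contains $Y$.
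\end{lemma}

The second is due to Pila \cite[Thm.~A]{pila}.

\begin{lemma}\label{l:pila}
Let $Y\subset \AA^N$ be a geometrically integral variety defined over $\QQ$, of
dimension $m\geq 1$ and degree $e$. Let $\ve>0$. Then $Y$ contains
$O_{e,N,\ve}(B^{m-1+1/e+\ve})$ integer points with $|\x|\leq B$.
\end{lemma}

Recall that an irreducible variety of degree $e$ is cut out, as a set, by
polynomials of degree at most $e$. If such a variety $Y$ is not defined over
$\QQ$, then its rational points also lie on a conjugate variety distinct from
$Y$. They therefore lie on a single hypersurface of degree at most $e$ which
does not contain $Y$.

Let $X\subset \AA^n$ be the hypersurface $f=0$ and let
$X_\infty\subset \PP^{2a}$ be the hypersurface $F=0$. The latter is
non-singular of dimension $2a-1$.

\begin{lemma}\label{l:lef}
Every irreducible subvariety of $X_\infty$ of dimension at least $a$ has degree
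at least $d$. The same is true of every irreducible subvariety of $X$ of
dimension at least $a+1$.
\end{lemma}

\begin{proof}
Let $Z\subset X_\infty$ have codimension $c\leq a-1$. Then
$2c<\dim X_\infty$. By the Lefschetz hyperplane theorem,
$H^{2c}(X_\infty(\CC),\ZZ)$ is generated by the $c$th power of the hyperplane
class, which has degree $d$. Hence $d\mid \deg Z$.

If $Y\subset X$ has dimension at least $a+1$, then its projective closure meets
the hyperplane at infinity in a subset of $X_\infty$ of pure dimension
$\dim Y-1\geq a$. Each component of this set has degree at most $\deg Y$, which
proves the second part.
\end{proof}

\begin{lemma}\label{l:cover}
For any $B\geq 1$, the points counted by $N(f;B)$ lie on $O(B^\delta)$
irreducible subvarieties of $X$, each of dimension at most $a$ and degree
$O(1)$.
\end{lemma}

\begin{proof}
Let $Y\subset X$ be irreducible, of degree $e=O(1)$ and dimension $m$, where
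$a<m\leq 2a$. Lemma \ref{l:lef} gives $e\geq d$, so that
$$
\frac{m+1}{e^{1/m}}\leq \frac{2k-1}{d^{1/(2k)}}\leq \frac{2k-1}{4k^2}.
$$
We apply Lemma \ref{l:det} to the projective closure of $Y$ with
$\ve=1/(4k^2)$, or the remark following Lemma \ref{l:pila} if $Y$ is not
defined over $\QQ$. By B\'ezout's theorem, the integer points of $Y$ with
$|\x|\leq B$ lie on $O(B^{1/(2k)})$ irreducible subvarieties of $Y$, of
dimension less than $m$ and degree $O(1)$.

We begin with the components of $X$, which have dimension $2a$, and repeatedly
apply this process to each variety of dimension greater than $a$. It stops
after at most $a$ rounds, leaving $O(B^{a/(2k)})$ varieties.
\end{proof}

\subsection{Linear spaces}

Let $\mathcal{L}$ be the set of $a$-dimensional vector subspaces
$\Lambda\subset \AA^n$ which are defined over $\QQ$ and on which $F$ vanishes.
For $\Lambda\in \mathcal{L}$, let $H(\Lambda)$ be the least $H$ such that
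$\Lambda$ is spanned by integer vectors $\bv$ with $|\bv|\leq H$. This is the
largest successive minimum of the lattice $\Lambda\cap \ZZ^n$. The set
$\mathcal{L}$ need not be finite a priori, but we have the following
substitute.

\begin{lemma}\label{l:sum}
We have $\sum_{\Lambda\in \mathcal{L}}H(\Lambda)^{-1}\ll 1$.
\end{lemma}

\begin{proof}
Let $H$ be a positive integer and put $T=AH$, where $A$ is a positive integer
to be chosen in terms of $d$ and $n$. We apply Lemma \ref{l:cover} with $F$ in
place of $f$ and $aTH$ in place of $B$. This produces a collection
$\mathcal{Y}$ of $O((TH)^\delta)$ irreducible varieties.

Let $\Lambda\in \mathcal{L}$ have a basis of integer vectors
$\bv_1,\dots,\bv_a$ with $|\bv_i|\leq H$. The $T^a$ points
$$
c_1\bv_1+\dots+c_a\bv_a, \quad (c_1,\dots,c_a\in\{1,\dots,T\}),
$$
are covered by $\mathcal{Y}$. By Lemma \ref{l:trivial}, a member of
$\mathcal{Y}$ which does not contain $\Lambda$ contains $O(T^{a-1})$ of them.
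Since $2\delta<1$, such members account for
$$
\ll (TH)^\delta T^{a-1}=A^{-\delta}T^{a-1+2\delta}\leq A^{-\delta}T^a
$$
points in all, with an implied constant independent of $A$. If $A$ is large
enough then some member of $\mathcal{Y}$ must contain $\Lambda$. This member is
irreducible of dimension at most $a$, and so is equal to $\Lambda$. It follows
that
$$
\#\{\Lambda\in \mathcal{L}:H(\Lambda)\leq H\}\leq \#\mathcal{Y}\ll H^{2\delta}.
$$
The lemma follows on summing over dyadic intervals.
\end{proof}

\begin{lemma}\label{l:parallel}
For each $\Lambda\in \mathcal{L}$, only $O(1)$ translates of $\Lambda$ are
contained in $X$.
\end{lemma}

\begin{proof}
After a linear change of variables we may write
$\x=(\bu,\y)\in \AA^a\times\AA^{a+1}$, with $\Lambda$ given by $\y=\0$. The
translates in question correspond to the points $\y$ for which $f(\bu,\y)$
vanishes identically in $\bu$. These form a closed set cut out by polynomials
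of degree at most $d$. By B\'ezout's theorem it is enough to show that this set
is finite.

If not, it has complex points $\y_j$ with $|\y_j|\to \infty$, and we may assume
that $\y_j/|\y_j|$ converges to some $\bv\neq \0$. For any $\bu\in \CC^a$ we
have
$$
F(\bu,\bv)=\lim_{j\to\infty}|\y_j|^{-d}f(|\y_j|\bu,\y_j)=0.
$$
Thus $X_\infty$ contains a linear space of projective dimension $a$, contrary
to Lemma \ref{l:lef}, whose proof applies equally over $\CC$.
\end{proof}

\subsection{Proof of Theorem \ref{t:d}}

We estimate the contribution to $N(f;B)$ from each of the $O(B^\delta)$
varieties $Y$ in Lemma \ref{l:cover}.

If $\dim Y<a$, or if $Y$ is not defined over $\QQ$, then the integer points of
$Y$ lie in a closed set of dimension at most $a-1$ and bounded degree. They
contribute $O(B^{a-1})$, by Lemma \ref{l:trivial}. If $Y$ is defined over $\QQ$
and has dimension $a$ and degree at least $2$, then it contributes
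$O_\ve(B^{a-1/2+\ve})$, by Lemma \ref{l:pila}. On taking $\ve=1/(2k)$, we see
that all these varieties together contribute
$$
\ll B^{\delta+a-1/2+1/(2k)}=B^a.
$$

Each remaining $Y$ is an affine linear space of dimension $a$, which is defined
over $\QQ$ and contained in $X$. It is therefore a translate of some
$\Lambda\in \mathcal{L}$. Let $1\leq \lambda_1\leq \dots\leq\lambda_a=H(\Lambda)$
be the successive minima of $\Lambda\cap\ZZ^n$. Any two integer points of $Y$
differ by a vector in this lattice. Hence the number with $|\x|\leq B$ is
$$
\ll \prod_{i=1}^a\left(1+\frac{B}{\lambda_i}\right)
\ll B^{a-1}+\frac{B^a}{H(\Lambda)}.
$$
By Lemmas \ref{l:sum} and \ref{l:parallel}, the linear spaces contribute
$$
\ll B^{\delta+a-1}+B^a\sum_{\Lambda\in \mathcal{L}}\frac1{H(\Lambda)}\ll B^a.
$$
Thus $N(f;B)\ll B^a$, which completes the proof of Theorem \ref{t:d}.

\end{document}
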